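\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\def\p{\partial}
\def\n{\nabla}
\def\mb{\mathbb}
\def\mc{\mathcal}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Simultaneous uniformization by minimal surfaces]{SIMULTANEOUS UNIFORMIZATION BY MINIMAL SURFACES AND RIGIDITY OF MEAN CONVEX HYPERBOLIC 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

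\begin{abstract}
Let $S$ be a closed oriented surface of genus at least two. We prove that any two distinct points of its Teichm\"uller space are induced on the boundary of $S\times[0,1]$ by exactly one hyperbolic metric with minimal boundary. For this manifold and zero mean curvature, this solves Anderson's problem of finding the Einstein metrics with prescribed conformal class and mean curvature on the boundary. More generally, we parametrize all mean convex hyperbolic metrics on $S\times[0,1]$ by the conformal class and the mean curvature half-density of the boundary. The main step is an infinitesimal rigidity theorem which holds for every compact oriented mean convex hyperbolic $3$-manifold without Killing fields. The boundary need not be convex, and the holonomy need not be discrete.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Hyperbolic $3$-manifolds with boundary are flexible, and a basic problem is to find boundary data which determine them. The model result is the simultaneous uniformization theorem of Bers \cite{Bers}: any two points of Teichm\"uller space are the conformal structures at infinity of a unique quasi-Fuchsian manifold. Here we prove such a theorem with the two surfaces at infinity replaced by minimal surfaces.

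At finite distance, the problem is well understood for convex boundaries. Labourie \cite{Lab} proved that on the boundary of a manifold which admits a strictly convex hyperbolic metric, every metric of curvature greater than $-1$ is induced by one. Schlenker \cite{Sch} proved uniqueness, and Dular and Schlenker \cite{DS} recently obtained uniqueness for the boundary of the convex core. A minimal surface is a saddle, so these results do not apply to it. Uhlenbeck \cite{Uhl} and Taubes \cite{Tau} studied germs of hyperbolic metrics along one closed minimal surface. Such germs depend on as many parameters as a pair of points of Teichm\"uller space.

For general boundaries, Anderson \cite{And} showed that the induced metric is not an elliptic boundary condition for the Einstein equation, while the conformal class together with the mean curvature is one; see also Witten \cite{Wit}. This leads to the problem of deciding which such data are realized, and by how many metrics. In dimension three, An and Huang \cite{AH} proved that Anderson's boundary map is a local diffeomorphism at generic metrics. That result does not decide whether a given metric is rigid, and it gives no global uniqueness.

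Let $S$ be a closed oriented surface of genus at least two, let $\mc T$ be its Teichm\"uller space, and put $W=S\times[0,1]$. A hyperbolic metric is a metric of curvature $-1$ which is smooth up to the boundary. It is not required to extend to a complete manifold. We write $\Diff(W,\p W)$ for the group of diffeomorphisms fixing $\p W$ pointwise.

\begin{thm}\label{main}
Let $c_0,c_1$ be conformal structures on $S$. If they define distinct points of $\mc T$, then there is a hyperbolic metric on $W$ with minimal boundary which induces $c_i$ on $S\times\{i\}$, and it is unique up to $\Diff(W,\p W)$. If they define the same point, there is no such metric.
\end{thm}

\begin{cor}\label{kleinian}
Suppose that a complete hyperbolic structure on $S\times\mb R$ contains two disjoint embedded minimal surfaces isotopic to $S\times\{0\}$. Then their marked conformal structures determine it up to isometry.
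\end{cor}

Theorem \ref{main} is a special case of a description of all \emph{mean convex} metrics, those whose boundary has mean curvature $H\geq0$. By the \emph{boundary data} of a metric we mean the conformal class $c$ of the boundary and the half-density $H\sqrt{dA}$, an invariant which comes from surface theory \cite{KPP}. On $\p W$ we write the induced metric as $e^{2w}g_c$, where $g_c$ is the hyperbolic metric in the class $c=(c_0,c_1)$, and we identify the half-density with the function
$$U=He^{w}.$$
Call $(c,U)$ \emph{admissible} if $U\geq 0$ and, in case $U\equiv0$, the structures $c_0,c_1$ define distinct points of $\mc T$. All spaces carry the $C^\infty$ topology.

\begin{thm}\label{meanconvex}
The boundary data define a homeomorphism from the space of mean convex hyperbolic metrics on $W$, modulo $\Diff(W,\p W)$, onto the space of admissible pairs $(c,U)$.
\end{thm}

The proof rests on a rigidity theorem which needs no topological hypothesis. Let $M$ be a compact connected oriented $3$-manifold with nonempty boundary.

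\begin{thm}\label{rigidity}
Let $g$ be a mean convex hyperbolic metric on $M$ with no nonzero Killing field. Let $\dot g$ be a smooth solution of the linearization of $\Ric_g+2g=0$ which preserves the boundary data to first order. Then $\dot g=\mc L_Yg$ for a vector field $Y$ vanishing on $\p M$.
\end{thm}

At a minimal boundary, fixing $H\sqrt{dA}$ to first order is the same as fixing $H$. So there the genericity in \cite{AH} can be removed.

\begin{cor}\label{anderson}
Let $g$ be any hyperbolic metric on $M$ with minimal boundary. Then Anderson's map $g\mapsto(c,H)$, defined on hyperbolic metrics modulo $\Diff(M,\p M)$, is a local homeomorphism at $g$.
\end{cor}

For manifolds other than $W$ we obtain only these local statements. For $H\not\equiv0$ we do not prove uniqueness with $H$ itself prescribed.

Let us outline the argument. A deformation $\dot g$ gives a closed $1$-form $\alpha_0$ with values in the flat bundle $(E,D)$ of Killing fields. As in the work of Weil \cite{Weil} and of Hodgson and Kerckhoff \cite{HK}, one wants to replace it by a symmetric traceless form $\alpha_0+Ds$ and integrate by parts. On a saddle boundary the resulting boundary term has no sign. We therefore allow an error governed by one function $p$. The pair $(s,p)$ then solves a Dirac equation, and the symmetric traceless part $Q$ of $\alpha_0+Ds$ satisfies
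$$\int_M\Big(|Q|^2+\frac32|\n p|^2+\frac{16}3|p|^2\Big)=(Bu,u).$$
Here $B$ is a self-adjoint operator on $\p M$, and $u$ is the boundary value of $(s,p)$, shifted by the variation of the conformal factor. We require $u$ to lie in the negative spectral subspace of $B$. Mean convexity makes this boundary problem solvable, as it does for spinors in the work of Hijazi, Montiel and Zhang \cite{HMZ}. Rigidity and a compactness theorem show that the boundary map of $W$ is a finite covering. A fixed point theorem and a maximum principle then show that every sheet contains the same Fuchsian metric.

Section \ref{sec1} collects the tools. Theorem \ref{rigidity} and Corollary \ref{anderson} are proved in Section \ref{sec2}. Theorems \ref{main} and \ref{meanconvex} and Corollary \ref{kleinian} are proved in Section \ref{sec3}.

\section{Preliminaries}\label{sec1}

\subsection{Mean convex hyperbolic manifolds}
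Let $g$ be a hyperbolic metric on $M$. It has a developing map $\dev:\widetilde M\to\mb H^3$, which is a local isometry equivariant under the holonomy. Let $\nu$ be the outward unit normal, $AX=\n_X\nu$ the shape operator, and $H=\frac12\tr A$. The mean curvature vector of the boundary is $-2H\nu$.

By Alexander, Berg and Bishop \cite{ABB}, a manifold with boundary has curvature at most $-1$ in the sense of Alexandrov if this bound holds for its sectional curvatures, and for those of the boundary at the planes all of whose normal curvature vectors point outward. If $H\geq0$, then $A=0$ at such a plane. With the Cartan--Hadamard theorem \cite[II.4.1]{BH} this gives:

\begin{thm}[\cite{ABB}]\label{cat}
If $g$ is mean convex, then $\widetilde M$ with its length metric is a $\mathrm{CAT}(-1)$ space.
\end{thm}

\begin{lemma}\label{quad}
Let $q_0,q_1$ be points of a $\mathrm{CAT}(-1)$ space at distances $r_0,r_1$ from a geodesic segment, and suppose that their nearest points $b_0,b_1$ on it are at distance $\ell>0$. Then
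$$\cosh d(q_0,q_1)\geq\cosh\ell\cosh r_0\cosh r_1-\sinh r_0\sinh r_1.$$
\end{lemma}
\begin{proof}
Glue the comparison triangles of $q_0b_0q_1$ and $b_0b_1q_1$ along $b_0q_1$. The angles $\theta_i$ of the resulting quadrilateral at $b_i$ lie in $[\pi/2,3\pi/2]$, so $\cos\theta_i\leq0$. The claim follows from the identity
\begin{align*}
\cosh d(q_0,q_1)={}&\cosh\ell\cosh r_0\cosh r_1\\
&-\sinh\ell\,(\sinh r_0\cosh r_1\cos\theta_0+\cosh r_0\sinh r_1\cos\theta_1)\\
&+\sinh r_0\sinh r_1(\cosh\ell\cos\theta_0\cos\theta_1-\sin\theta_0\sin\theta_1).\qedhere
\end{align*}
\end{proof}

\subsection{Minimal surfaces}
We use four classical results. In the first two, $M$ is mean convex.
\begin{enumerate}
\item[(i)] Each nonzero class in $H_2(M;\mb Z)$ has a representative of least mass. Its support is a closed, embedded, two-sided, stable minimal surface; see \cite{Sim}.
\item[(ii)] A smooth Jordan curve in $\p M$ which is null-homotopic in $M$ bounds an embedded stable minimal disk. The disk either lies in $\p M$ or meets $\p M$ only along the curve \cite{MY}.
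\item[(iii)] The second fundamental form of a two-sided stable minimal surface immersed in $\mb H^3$ is bounded by $C/r$ at points at distance at least $r$ from its boundary. Here $r\le1$ and $C$ is universal \cite{Schoen}.
\item[(iv)] If a nonconstant map $F\in C^1\cap W^{2,2}$ from a plane domain to $\mb R^3$ satisfies $|\Delta F|\leq C|\n F|$, then at every point $z_0$ one has $F_z=b(z-z_0)^{k-1}+o(|z-z_0|^{k-1})$ with $b\neq0$ and $k\geq1$ \cite{HW}.
\end{enumerate}

\begin{lemma}\label{area}
For any mean convex hyperbolic metric, $W$ contains a closed minimal surface, and each component of $\p W$ has area at least $2\pi$.
\end{lemma}
\begin{proof}
Apply (i) to the class of $S$, and let $\Sigma$ be a component of the support. Stability gives $\int_\Sigma|A_\Sigma|^2\leq2|\Sigma|$. The Gauss equation gives $|\Sigma|+\frac12\int_\Sigma|A_\Sigma|^2=-2\pi\chi(\Sigma)\geq4\pi$. Hence $|\Sigma|\geq2\pi$.
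\end{proof}

\subsection{The flat bundle of Killing fields}
Let $E=TM\otimes\mb C$. We extend $\la\,,\ra$ and the cross product complex bilinearly, so that $|s|^2=\la s,\bar s\ra$. The connection
$$D_Xs=\n_Xs+iX\times s$$
preserves both products. It is flat because $R(X,Y)s=(X\times Y)\times s$ in curvature $-1$. The map $s\mapsto\im s$ identifies parallel sections with Killing fields; see \cite{HK}.

\begin{lemma}\label{killing}
If $M$ contains a closed minimal surface, possibly in its boundary, then $E$ has no nonzero parallel section.
\end{lemma}
\begin{proof}
If $Ds=0$, then $\operatorname{Hess}|s|^2(X,X)=4|X\times s|^2$. So $\Delta|s|^2\geq4|s|^2$ on a minimal surface. If the surface is closed, $s$ vanishes on it, and hence everywhere.
\end{proof}

We regard an $E$-valued $1$-form $\alpha$ as a complex endomorphism of $TM$ and write
\begin{equation}\label{dec}
\alpha X=QX+\tau X+a\times X,
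\end{equation}
with $Q$ symmetric and traceless. For an exact form,
\begin{equation}\label{exact}
a(Ds)=\tfrac12\curl s-is,\qquad\tau(Ds)=\tfrac13\dv s.
\end{equation}
Define a real $2$-form by $\omega(\alpha)(X,Y)=\im\la\alpha X,\overline{\alpha Y}\ra$.

\begin{lemma}\label{stokes}
If $\alpha$ is $D$-closed, then $\dv a=-3i\tau$ and
$$\int_M\big(|Q|^2-2|a|^2-6|\tau|^2\big)=\int_{\p M}\omega(\alpha).$$
\end{lemma}
\begin{proof}
Define $(\curl\alpha)(X\times Y)=(\n_X\alpha)Y-(\n_Y\alpha)X$. Since
$$\alpha X\times Y+X\times\alpha Y=(\tr\alpha-\alpha^T)(X\times Y),$$
closedness means $\curl\alpha=-i(\tr\alpha-\alpha^T)$. The trace of this equation is $2\dv a=-6i\tau$. Moreover,
\begin{align*}
*d\omega(\alpha)=\im\la\curl\alpha,\bar\alpha\ra&=\tr(\alpha\bar\alpha)-|\tr\alpha|^2\\
&=|Q|^2-2|a|^2-6|\tau|^2.\qedhere
\end{align*}
\end{proof}

\subsection{Elliptic boundary problems}
We denote the Hermitian $L^2$ product on $\p M$ by $(\,,)$.

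\begin{thm}[\cite{APS,BB}]\label{aps}
Let $P$ be an operator of Dirac type on $M$, with symbol $\sigma$ in the direction $\nu$. Suppose that along $\p M$ we have $P=\sigma(\n_\nu-B)$ up to terms of order zero, where $B$ is a formally self-adjoint first order operator on $\p M$. Let $\mc N$ be the closed span of the eigensections of $B$ with strictly negative eigenvalue.

Then $P$ is Fredholm from the $H^1$ sections with boundary value in $\mc N$ to the $L^2$ sections, and smooth right-hand sides have smooth solutions. The cokernel consists of the smooth solutions of $P^*u'=0$ whose boundary value is orthogonal to $\sigma\mc N$.
\end{thm}

For a fixed hyperbolic metric $g_0$, put
$$\beta(g)=\delta_{g_0}g+\tfrac12d\tr_{g_0}g,\qquad\Phi(g)=\Ric_g+2g+\delta_g^*\beta(g).$$

\begin{thm}[{\cite[Sections 2 and 3]{And}}]\label{elliptic}
The linearization at $g_0$ of $g\mapsto(\Phi(g),\beta(g)|_{\p M},c,H)$ is an elliptic boundary problem of index zero. Every metric close to $g_0$ can be made to satisfy $\beta(g)=0$ by an element of $\Diff(M,\p M)$ close to the identity.
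\end{thm}

\section{Variations of hyperbolic metrics with boundary}\label{sec2}

\subsection{The boundary term}
On $\p M$, let $JX=\nu\times X$ and let $(e_1,e_2,\nu)$ be a positive orthonormal frame. In boundary formulas, $\n$ and $\dv$ are the intrinsic operators, and $\rot v=-\dv(Jv)$.

Let $\dot g$ be as in Theorem \ref{rigidity}. The boundary conditions say that for some real function $\varphi$,
\begin{equation}\label{bc}
\dot g|_{T\p M}=2\varphi\,g|_{T\p M},\qquad\dot H+\varphi H=0.
\end{equation}

\begin{lemma}\label{alpha}
There is a $D$-closed form $\alpha_0=\theta+i\eta$, with $\theta,\eta$ real and $\eta+\eta^T=\dot g$, such that
\begin{equation}\label{alpha0}
\alpha_0X=JLX+i\varphi X+\la J\n\varphi,X\ra\nu\qquad(X\in T\p M),
\end{equation}
where $L$ is a real, symmetric, traceless endomorphism of $T\p M$.
\end{lemma}
\begin{proof}
Put $g_t=g+t\dot g$. Choose bundle isometries $P_t:(TM,g_t)\to(TM,g)$ with $P_0=\mathrm{Id}$, such that $P_t$ is multiplication by $\sqrt{1+2t\varphi}$ on $T\p M$. Then $P_t\nu_t=\nu$. The connections $\n^t=P_t\n^{g_t}P_t^{-1}$ preserve $g$, so their derivative at $t=0$ has the form $\dot\n_Xs=\theta X\times s$. Put $\eta=\dot P$. The connections $\n^t_X+i(P_tX)\times$ are flat to first order, so $\alpha_0=\theta+i\eta$ is closed.

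Let $X,Y$ be tangent to $\p M$. Differentiating $\n^t_X\nu=P_tA_tX$ gives $\theta X\times\nu=LX$, where $L=\dot A+\varphi A$. So the tangential part of $\theta X$ is $JLX$. By (\ref{bc}), $L$ is symmetric and traceless. Finally, the formula for a conformal change of connection shows that the tangential part of $\dot\n_XY$ is
$$\la\n\varphi,Y\ra X-\la X,Y\ra\n\varphi=\la J\n\varphi,X\ra JY.$$
This gives $\la\theta X,\nu\ra=\la J\n\varphi,X\ra$.
\end{proof}

Along $\p M$ we write a section of $E$ as $s=v+f\nu$ with $v$ tangent, and a section $(s,p)$ of $E\oplus\mb C$ as $(v,f,p)$. Define
\begin{multline}\label{B}
B(v,f,p)=\big(\n f+J\n p-Av-iJv,\\-\dv v-2Hf-2ip,\ -\rot v+2if\big).
\end{multline}
This operator is formally self-adjoint. Put
$$a_\nu(\alpha)=\la a,\nu\ra=\tfrac12\big(\la\alpha e_1,e_2\ra-\la\alpha e_2,e_1\ra\big).$$

\begin{lemma}\label{boundary}
Let $(s,p)$ be a smooth section of $E\oplus\mb C$. Put $\alpha=\alpha_0+Ds$ and $u=(v,f,p+\varphi)$. Then
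$$\int_{\p M}\omega(\alpha)-4\re\int_{\p M}\bar p\,a_\nu(\alpha)=(Bu,u).$$
\end{lemma}
\begin{proof}
For a closed form $\gamma$, put
$$m(\gamma)=\gamma e_1\times e_2+e_1\times\gamma e_2=\sum_{j=1}^2\big(\la\gamma e_j,e_j\ra\nu-\la\gamma e_j,\nu\ra e_j\big).$$
The form $\la\gamma\wedge D\bar s\ra$ is exact, and $\overline{D_Xs}=D_X\bar s-2iX\times\bar s$. Therefore
$$\int_{\p M}\la\gamma\wedge\overline{Ds}\ra=-2i\int_{\p M}\la m(\gamma),\bar s\ra.$$
Since $\omega(\alpha)=\frac1{2i}\la\alpha\wedge\bar\alpha\ra$, we obtain
\begin{equation}\label{polar}
\int_{\p M}\omega(\alpha)=\int_{\p M}\omega(\alpha_0)-2\re\int_{\p M}\la m(\alpha_0),\bar s\ra-\int_{\p M}\la m(Ds),\bar s\ra.
\end{equation}
From (\ref{alpha0}),
$$\omega(\alpha_0)(e_1,e_2)=-\varphi\tr L=0,\qquad a_\nu(\alpha_0)=\tfrac12\tr L=0,$$
and $m(\alpha_0)=2i\varphi\nu-J\n\varphi$. For tangent $X$,
$$D_Xs=\n_Xv+fAX-ifJX+\la\n f-Av-iJv,X\ra\nu.$$
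Hence
\begin{align*}
m(Ds)&=(\dv v+2Hf)\nu-\n f+Av+iJv,\\
a_\nu(\alpha)&=a_\nu(Ds)=\tfrac12\rot v-if.
\end{align*}
Integration by parts gives $\int\la J\n\varphi,\bar v\ra=-\int\varphi\rot\bar v$, so the middle term in (\ref{polar}) equals $-4\re\int_{\p M}\varphi\,a_\nu(\alpha)$. The left side of the asserted identity is thus
$$-\int_{\p M}\la m(Ds),\bar s\ra+2\re\int_{\p M}(\bar p+\varphi)(-\rot v+2if).$$
One more integration by parts identifies this with $(Bu,u)$.
\end{proof}

\subsection{A Dirac equation}
On sections of $E\oplus\mb C$, consider
$$\mc D(s,p)=(\curl s+\n p,\ -\dv s).$$
This is a formally self-adjoint operator of Dirac type with real coefficients. Let $a_0,\tau_0$ be the components of $\alpha_0$ in (\ref{dec}).

\begin{prop}\label{identity}
Suppose that
\begin{equation}\label{dirac}
(\mc D-2i)(s,p)=(-2a_0,\ 3\tau_0).
\end{equation}
Then the components of $\alpha=\alpha_0+Ds$ satisfy $a=-\frac12\n p$ and $\tau=-\frac{2i}3p$. Moreover, with $u=(v,f,p+\varphi)$,
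\begin{equation}\label{key}
\int_M\Big(|Q|^2+\frac32|\n p|^2+\frac{16}3|p|^2\Big)=(Bu,u).
\end{equation}
\end{prop}
\begin{proof}
The formulas for $a$ and $\tau$ follow from (\ref{exact}). Lemma \ref{stokes} then gives $\Delta p=4p$ and
$$\int_M\Big(|Q|^2-\frac12|\n p|^2-\frac83|p|^2\Big)=\int_{\p M}\omega(\alpha).$$
Since $\p_\nu p=-2a_\nu(\alpha)$, Green's formula gives
$$\int_M\big(2|\n p|^2+8|p|^2\big)=-4\re\int_{\p M}\bar p\,a_\nu(\alpha).$$
Add these two equations and apply Lemma \ref{boundary}.
\end{proof}

The symbol of $\mc D$ in the direction $\nu$ is $\sigma(v,f,p)=(Jv,p,-f)$. Up to terms of order zero, along $\p M$,
\begin{align*}
\mc D(v,f,p)&=(J\n_\nu v-J\n f+\n p,\ \p_\nu p+\rot v,\ -\p_\nu f-\dv v)\\
&=\sigma(\n_\nu-B)(v,f,p).
\end{align*}
So Theorem \ref{aps} applies to $\mc D-2i$ and $B$. Let $\bar B$ be the operator (\ref{B}) with $i$ replaced by $-i$. Then
\begin{align*}
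B\sigma(v,f,p)&=(\n p-J\n f-AJv+iv,\\
&\qquad\ \rot v-2Hp+2if,\ -\dv v+2ip),\\
\sigma\bar B(v,f,p)&=(J\n f-\n p-JAv-iv,\\
&\qquad\ -\rot v-2if,\ \dv v+2Hf-2ip).
\end{align*}
Since $AJ+JA=2HJ$, the sum involves the shape operator only through its trace:
\begin{equation}\label{anti}
B\sigma+\sigma\bar B=-2H\sigma.
\end{equation}

\begin{lemma}\label{solve}
If $H\geq0$ and $E$ has no nonzero parallel section, then {\rm(\ref{dirac})} has a smooth solution with $(v,f,p+\varphi)\in\mc N$.
\end{lemma}
\begin{proof}
Extend $\varphi$ smoothly to $M$ and take $(s,p+\varphi)$ as the unknown. It suffices to show that the cokernel in Theorem \ref{aps} is zero.

An element $u'$ of the cokernel satisfies $(\mc D+2i)u'=0$ and $u'|_{\p M}=\sigma y$ with $y\perp\mc N$. In particular $(By,y)\geq0$. Its conjugate $\bar u'=(s',p')$ solves $(\mc D-2i)\bar u'=0$, and (\ref{anti}) gives
$$(B\bar u',\bar u')=(B\sigma\bar y,\sigma\bar y)=-(By,y)-2\int_{\p M}H|y|^2\leq0.$$
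Now apply Proposition \ref{identity} with $\alpha_0=0$ and $\varphi=0$. It shows that $p'=0$ and that all three components of $Ds'$ vanish. So $s'$ is parallel, and $u'=0$.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Take the solution given by Lemma \ref{solve}. The left side of (\ref{key}) is nonnegative, and the right side is negative unless $u=0$. Hence $u$, $Q$ and $p$ vanish. This means that $s|_{\p M}=0$ and $\alpha_0=-Ds$. Symmetrizing the imaginary part gives $\dot g=\mc L_Yg$ with $Y=-\im s$.
\end{proof}

\begin{prop}\label{local}
Let $g_0$ be a mean convex hyperbolic metric on $M$ with no nonzero Killing field. Then all boundary data close to those of $g_0$ are induced by a hyperbolic metric close to $g_0$. This metric depends continuously on the data, and it is unique near $g_0$ up to $\Diff(M,\p M)$.
\end{prop}
\begin{proof}
Replace $H$ by $H\sqrt{dA}$ in Theorem \ref{elliptic}. Apart from a positive factor, this changes the linearization by a boundary term of lower order. So the problem remains elliptic of index zero.

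Suppose that $g$ is near $g_0$, that $\Phi(g)=0$, and that $\beta(g)=0$ on $\p M$. The Bianchi identity gives $(\n^*\n-\Ric_g)\beta(g)=0$. Since $\Ric_g<0$, we get $\beta(g)=0$, and $g$ is hyperbolic.

For the same reason, an element $\dot g$ of the kernel of the linearized problem solves the linearized Einstein equation and has $\beta(\dot g)=0$. It is smooth by ellipticity. By Theorem \ref{rigidity}, $\dot g=\mc L_Yg_0$ with $Y|_{\p M}=0$. Now $\beta(\dot g)=0$ reads $(\n^*\n+2)Y=0$, so $Y=0$.

The linearization is therefore invertible. The inverse function theorem in H\"older spaces, elliptic regularity and the last assertion of Theorem \ref{elliptic} complete the proof.
\end{proof}

If $\p M$ is minimal, there are no nonzero Killing fields by Lemma \ref{killing}, and the linearized conditions for $H$ and $H\sqrt{dA}$ agree. So the same proof gives Corollary \ref{anderson}. By Lemmas \ref{area} and \ref{killing}, Proposition \ref{local} applies to every mean convex hyperbolic metric on $W$.

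\section{Simultaneous uniformization}\label{sec3}

\subsection{Estimates on the boundary}
We write $\|\cdot\|_k$ for the $C^{k,1/2}$ norm on $\p W$.

\begin{prop}\label{estimate}
Fix $\Lambda>0$ and a compact set $\mc C$ of conformal structures on $\p W$. There is a constant $C_0\geq1$ such that every mean convex hyperbolic metric on $W$ with $c\in\mc C$ and $U\leq\Lambda$ satisfies
$$e^w\geq C_0^{-1},\qquad\|e^w\|_0\leq C_0.$$
For these metrics, a bound on $\|U\|_k$ gives bounds on $\|e^w\|_{k+1}$ and $\|A\|_k$.
\end{prop}
\begin{proof}
With respect to $g_c$, the Gauss equation is
$$\Delta w=e^{2w}-1-e^{2w}\det A\geq e^{2w}-1-U^2.$$
So $e^{2w}\leq1+\Lambda^2$. The restriction $F:\widetilde S\to\mb H^3$ of $\dev$ to a boundary component is conformal, with tension field $-2Ue^w\nu$. Thus $F$ has bounded differential and bounded tension. It is therefore locally bounded in $W^{2,q}$ for every $q<\infty$, which bounds $\|e^w\|_0$. Once $w$ is bounded below, the last assertion follows from Schauder estimates for the same equation.

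Suppose that $\min w_n\to-\infty$ on one boundary component, for a sequence of metrics $g_n$. Normalize the maps $F_n$ by isometries and pass to a subsequence, so that $c_n$ converges and $F_n\to F$ locally in $C^1$. The limit is weakly conformal and locally satisfies $|\Delta F|\leq C|\n F|$. It is nonconstant by Lemma \ref{area}, and $dF$ vanishes at some point $z=0$.

Use coordinates $(y',y_3)\in\mb C\times\mb R$ in the Klein model centered at $F(0)$. By (iv) and conformality, we can arrange that
$$F(z)=(z^k,0)+o(|z|^k),\qquad k\geq2,$$
with the corresponding expansion for $dF$. Fix a small $\epsilon>0$, and put $P=\{|z|\leq\delta\}$ and $r=\delta^k$. If $\delta$ is small and then $n$ is large, the following hold.
\begin{itemize}
\item The image $F_n(P)$ lies in the convex set $Z=\{|y'|\leq2r,\ |y_3|\leq\epsilon r\}$, and $|y'|>0.9r$ on $\p P$.
\item The set $\Gamma=P\cap\{|y'|=r/2\}$ is a circle, and $y'$ maps it onto $\{|y'|=r/2\}$ as a $k$-fold covering.
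\item One vertical direction, say $\p/\p y_3$, points strictly into $W$ at every point of $\Gamma$.
\end{itemize}

Let $\Sigma\subset(\widetilde W,g_n)$ be the lift of the stable disk given by (ii), with $\p\Sigma=\p P$. By the convex hull property, $\dev(\Sigma)\subset Z$. By (iii), the curvature of $\Sigma$ is at most $C/r$ where $|y'|<0.8r$. As $Z$ has height $2\epsilon r$, it follows for small $\epsilon$ that $\Sigma$ is nowhere vertical over the disk $\{|y'|<0.7r\}$. Over this disk, the projection $y'$ is a proper local diffeomorphism on $\Sigma$, and hence a trivial covering.

If $\Sigma=P$, this contradicts $k\geq2$. Otherwise $\Sigma\cup P$ bounds a compact region $\Omega\subset\widetilde W$. Since $\dev$ is an open map on the interior, $\dev(\Omega)\subset Z$. From each point of $\Gamma$, follow the upward vertical line in $\Omega$ until it first meets $\p\Omega$. It cannot end on $P$, because it would end on $\Gamma$, where it points inward. So it ends on $\Sigma$, transversally. We obtain a continuous injection $\Gamma\to\Sigma$ which commutes with $y'$. This again contradicts $k\geq2$.
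\end{proof}

\subsection{Compactness}

\begin{prop}\label{compact}
Let $g_n$ be mean convex hyperbolic metrics on $W$ whose boundary data converge to an admissible pair $(c,U)$. Then a subsequence converges smoothly modulo $\Diff(W,\p W)$.
\end{prop}
\begin{proof}
By Proposition \ref{estimate}, we may assume that the induced metrics and shape operators converge smoothly. Using the normal exponential map in $\mb H^3$, attach to $(W,g_n)$ an outer hyperbolic collar of fixed width $\epsilon$, and call the result $\widehat W_n$. In the universal cover of $\widehat W_n$, each point of $\widetilde W$ is the center of a ball of radius $\epsilon$ which $\dev$ maps injectively onto a ball in $\mb H^3$. In these balls, $\p\widetilde W$ is an embedded surface with uniformly bounded curvature.

\emph{Step 1: the metrics do not collapse.} Let $\ell_n(x)\in(0,\infty]$ be the time at which the inward normal geodesic from $x\in\p W$ first returns to $\p W$. Suppose that $\ell_n(x_n)\to0$. The boundary sheets at the two ends of this geodesic are disjoint, so they are graphs over a common disk of fixed size. Their limits touch without crossing, and their mean curvature vectors point towards each other. By the strong maximum principle, the limits coincide and are minimal. So $\ell_n\to0$ uniformly on a neighborhood of $x_n$ of fixed size.

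Repeating this finitely many times, we find that $\ell_n\to0$ uniformly on a whole component of $\p W$. The normal segments from that component define a local diffeomorphism $S\times[0,1]\to W$ which preserves the boundary. It is a covering, and it has degree one because $\p W$ has two components. The endpoint map is thus a diffeomorphism between the two components, homotopic to the identity of $S$, whose dilatation tends to $1$. Hence $U\equiv0$ and $c_0,c_1$ define the same point of $\mc T$. This contradicts admissibility. So $\ell_n$ is bounded below, and $\p W$ has an inner collar of fixed width.

\emph{Step 2: the diameters are bounded.} Fix $x\in\widetilde S$, and let $I_n$ be the geodesic from $(x,0)$ to $(x,1)$ in the $\mathrm{CAT}(-1)$ space $(\widetilde W,g_n)$. Suppose that its length tends to infinity. Each element of $\pi_1(S)$ moves both endpoints a bounded distance. On the part of $I_n$ within any fixed distance of the midpoint $o_n$, it therefore agrees with a bounded translation along $I_n$, up to an error tending to zero. So every commutator moves $o_n$ by an amount tending to zero.

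Choose two commutators which generate a nonabelian free group. After replacing them by bounded powers, we may assume for large $n$ that both are $C^1$-close to the identity on the $\epsilon$-ball about $o_n$. As in the proof of the Margulis lemma, their iterated commutators then converge to the identity there. These elements are nontrivial, which contradicts proper discontinuity.

So the lengths of $I_n$ are bounded, and the geodesic homotopy between the two boundary inclusions has uniformly bounded tracks. This homotopy is a map $W\to W$ which is the identity on the boundary, so it is onto. The diameters are therefore bounded.

\emph{Step 3: convergence.} Balls of radius $\epsilon/4$ in $\widehat W_n$ centered on $\p W$ have volume bounded below. By Step 2 and volume comparison along chains of balls, the same holds for all centers in $W$. By \cite{CGT}, the injectivity radius of $\widehat W_n$ is bounded below on $W$.

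Cheeger--Gromov compactness, together with the uniform collars, gives a compact manifold $W_\infty$ and diffeomorphisms $\psi_n:W_\infty\to W$ such that a subsequence of $\psi_n^*g_n$ converges smoothly. The metrics $g_n|_{\p W}$ also converge, so a subsequence of $\psi_n|_{\p W_\infty}$ converges smoothly. After a small correction in a collar, these restrictions are independent of $n$. For fixed $N$, the maps $\psi_n\psi_N^{-1}$ lie in $\Diff(W,\p W)$ and have the required property.
\end{proof}

\subsection{Equal conformal structures}
Let $c_0$ be a conformal structure on $S$ and let $R>0$. The \emph{Fuchsian slab}
$$\big(S\times[-R,R],\ dt^2+\cosh^2t\;g_{c_0}\big)$$
has constant boundary mean curvature $\tanh R$.

\begin{prop}\label{diagonal}
Let $g$ be a hyperbolic metric on $W$ with $c_1=c_0$ and $H\equiv\tanh R$, where $R>0$. Then $g$ is the Fuchsian slab, up to $\Diff(W,\p W)$.
\end{prop}
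\begin{proof}
Put $h=\tanh R$. Let $d_0$ be the distance between the two components of $\p W$. A shortest arc between them is orthogonal to both. Parametrize it by $|t|\leq d_0/2$. Its index form
$$I(Y)=\int\big(|Y'|^2+|Y|^2\big)\,dt-\sum_{t=\pm d_0/2}\la AY,Y\ra$$
is nonnegative on normal fields. Take $Y_j=e_j\cosh t/\cosh(d_0/2)$, where $e_1,e_2$ are parallel and orthonormal. Then
\begin{equation}\label{index}
0\leq I(Y_1)+I(Y_2)=4\tanh(d_0/2)-4h.
\end{equation}
So $d_0\geq2R$.

Enlarge $W$ by a collar so thin that the new boundary is still mean convex. Let $d(x)$ be the distance from $(x,0)$ to $(x,1)$ in the universal cover of the enlarged manifold. This function descends to $S$, and $d(x)\geq d_0$. Suppose that it attains its maximum $d_1$ at $x_1$.

Extend the geodesic from $(x_1,0)$ to $(x_1,1)$ slightly at both ends. Near $(x_1,j)$, use Fermi coordinates: $r_j$ is the distance to the geodesic, and $t_j$ is the position of the nearest point, measured outward from $(x_1,j)$. Put $T=\tanh(d_1/2)$ and $G_j=t_j+\frac T2r_j^2$. Theorem \ref{cat}, Lemma \ref{quad} and the inequality $2r_0r_1\leq r_0^2+r_1^2$ give
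$$d_1\geq d(x)\geq d_1+G_0(x,0)+G_1(x,1)+o(|x-x_1|^2).$$
So the Laplacian of $G_0(\cdot,0)+G_1(\cdot,1)$ with respect to $g_{c_0}$ is nonpositive at $x_1$.

On the geodesic we have $\operatorname{Hess}G_j=T(g-dt_j^2)$. Both boundary metrics are conformal to $g_{c_0}$. So, with $\lambda_j=dt_j(\nu)$, this Laplacian equals
$$\sum_{j=0}^1e^{2w(x_1,j)}\big(T(1+\lambda_j^2)-2h\lambda_j\big).$$
It would be positive if $T>h$. Hence $d_1\leq2R$, and so $d\equiv d_0=2R$.

Thus $(x,0)$ and $(x,1)$ are joined by a shortest arc for every $x$, and equality holds in (\ref{index}). The fields $Y_j$ then lie in the kernel of $I$, which forces $A=h\,\mathrm{Id}$ at both ends. The normal exponential map of $S\times\{0\}$ is therefore a local isometry from the Fuchsian slab to $W$. It is the identity on the boundary, so it is a diffeomorphism.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem \ref{meanconvex}]
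We first show that the data of a mean convex metric are admissible. If they were not, then after an isotopy the boundary would be minimal with $c_0=c_1$. The restrictions $F_0,F_1$ of $\dev$ to the two boundary components would be equivariant harmonic immersions of the same Riemann surface. Their distance is subharmonic on $S$, hence constant, and it is zero because the curvature is negative and the maps have rank two. So $\dev$ would be equivariantly homotopic, relative to the boundary, to $(x,t)\mapsto F_0(x)$. By Stokes' theorem $W$ would have volume zero, which is absurd.

By Propositions \ref{local} and \ref{compact}, each admissible pair has finitely many preimages, and the preimages of all nearby pairs are given by the local inverses. These inverses have distinct values near the given pair. Otherwise a limit of isometries fixing $\p W$ would identify two of the original preimages. So the boundary map is a finite covering of the space of admissible pairs.

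This space is connected: the pairs with $U>0$ form a connected set, and any pair is joined to that set by adding constants to $U$. Hence the number $N$ of sheets is constant. Fuchsian slabs show that $N\geq1$.

To prove that $N=1$, fix $c=(c_0,c_0)$ and apply Proposition \ref{estimate} with $\Lambda=1$. Starting from $C_0$, choose constants $C_k\geq1$ such that $\|U\|_k\leq C_k$ implies $\|e^w\|_{k+1}\leq C_{k+1}$. Put $h=1/(2C_0)$ and
$$\mc K=\{U\in C^\infty(\p W):\ h/C_0\leq U\leq1,\ \ \|U\|_k\leq C_k\text{ for all }k\geq0\}.$$
This is a nonempty compact convex set, so the covering is trivial over $\{c\}\times\mc K$. Each of its $N$ sections assigns to $U\in\mc K$ a metric, with conformal factor $w[U]$ on the boundary. The map
$$U\longmapsto he^{w[U]}$$
is continuous and sends $\mc K$ into itself. By the Schauder--Tychonoff theorem it has a fixed point. At that point $H=Ue^{-w}\equiv h$. By Proposition \ref{diagonal}, the corresponding metric is the Fuchsian slab determined by $c_0$ and $h$. So all $N$ sections pass through the same point, and $N=1$.
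\end{proof}

Theorem \ref{main} is the case $U\equiv0$.

\begin{proof}[Proof of Corollary \ref{kleinian}]
The two minimal surfaces bound a product region. By Theorem \ref{main}, their marked conformal structures determine this region up to an isometry which preserves the marking. They therefore determine the holonomy of $\pi_1(S)$ up to conjugation in the isometry group of $\mb H^3$, and the holonomy determines the complete structure.
\end{proof}

\end{document}
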